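\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{keywords}{Keywords}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\hq}{/\!\!/}
\newcommand{\step}[1]{\smallskip\noindent\underline{#1}\ }

\begin{document}
\title{A converse to the Riemann-Roch-Grothendieck theorem for flat vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

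\begin{abstract}
By a theorem of Bismut and Lott, the alternating sum of the Borel classes of the fibrewise cohomology of a smooth fibre bundle is zero. We prove a converse.

Fix $D\ge12$. Integral flat bundles $V_4,\dots,V_{D-4}$ on a compact manifold which satisfy this relation and Poincar\'e duality are, up to a finite covering of the base and a common multiple, the cohomology bundles of a smooth bundle of closed $D$-manifolds. The dimension $D$ depends neither on the base nor on the ranks.

For one flat bundle and its dual, fibres of dimension $7$ suffice. If the dimension of the fibres is left free, no covering is needed.
\begin{keywords} flat vector bundles, direct image, Borel classes, smooth fibre bundles, embedding calculus.
\end{keywords}
\noindent\textbf{AMS-classification:} Primary: 57R22, 58J20, secondary: 11F75, 19D10, 55R40, 57R67.
\end{abstract}

\section{Introduction:}
Let $\pi\colon M\to B$ be a smooth bundle with closed fibres $Z$. The direct image $\pi_!\xi$ of a flat bundle $\xi$ on $M$ is the alternating sum of the flat bundles $H^k(Z;\xi)$ on $B$. In \cite{Ber}, Berthomieu constructs a compatible direct image in multiplicative $K$-theory and follows a Borel class $\mathfrak B$ through it. The compatibility rests on the Riemann-Roch-Grothendieck theorem of Bismut and Lott \cite[theorem 3.17]{BL}:
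\[\mathfrak B(\pi_!\xi)=\int_Ze(TZ)\,\mathfrak B(\xi).\]
Write $b=-i\mathfrak B$, a real cohomology class of odd degree. For trivial $\xi$ the theorem says that
\begin{equation}\label{BL}
\sum_k(-1)^k\,b\big(H^k(Z;\Q)\big)=0\quad\text{in }H^{\rm odd}(B;\R).
\end{equation}

This paper asks which flat bundles occur as the $H^k(Z;\Q)$. Call \emph{lattice} a local system of finitely generated free abelian groups, and call a flat bundle \emph{integral} if it has the form $L\otimes\Q$ for a lattice $L$. The bundles $H^k(Z;\Q)$ are integral, they satisfy Poincar\'e duality if the fibres are oriented, and they satisfy \eqref{BL}. These three conditions turn out to be sufficient, up to two operations which Borel classes cannot detect: finite coverings and multiples. Throughout, $B$ is a compact connected manifold, possibly with boundary.

\begin{theorem}\label{main}
Let $D\ge12$ and let $V_4,\dots,V_{D-4}$ be integral flat bundles on $B$ such that $V_{D-k}\cong V_k^\vee$. Put $V_k=0$ for the other values of $k$. The following are equivalent:
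\begin{enumerate}
\item[(i)] $\sum_k(-1)^kb(V_k)=0$;
\item[(ii)] there are a finite covering $p\colon B'\to B$, an integer $N\ge1$ and a smooth bundle over $B'$, with closed connected oriented fibres $Z$ of dimension $D$, such that $H^k(Z;\Q)\cong p^*V_k^{\oplus N}$ for $0<k<D$.
\end{enumerate}
\end{theorem}

For even $D$, condition (i) follows from duality, so there is no obstruction at all. For one pair of dual degrees the fibre can be prescribed, the result is integral, and the dimension goes down to $7$:

\begin{theorem}\label{single}
Let $3\le k<l$ with $k+l$ odd, and let $L$ be a lattice on $B$. Then $b(L)=0$ if and only if there are a finite covering $p\colon B'\to B$, an integer $N\ge1$ and a smooth bundle over $B'$ whose fibre $Z$ is a connected sum of copies of $S^k\times S^l$, with $H_k(Z;\Z)\cong p^*L^{\oplus N}$.
\end{theorem}

The covering can be avoided by giving up control of the dimension:

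\begin{theorem}\label{stable}
Let $V_0,\dots,V_r$ be integral flat bundles on $B$. Then $\sum_i(-1)^ib(V_i)=0$ if and only if there are integers $N,s\ge1$ and a smooth bundle over $B$ itself, whose fibres are compact manifolds with boundary, with reduced rational cohomology $V_i^{\oplus N}$ in degree $s+i$ and zero in the other degrees.
\end{theorem}

Two consequences of theorem \ref{main} are proved in \S\ref{s:rel}. The first excludes further Riemann-Roch relations, linear or not, in these degrees.

\begin{corollary}\label{rel}
Let $D\ge12$. No nonzero element of the exterior algebra on the symbols $b_{4i+1}(H^k)$, with $i\ge1$ and $4\le k\le(D-2)/2$, vanishes on all smooth bundles of closed oriented $D$-manifolds.
\end{corollary}

\begin{corollary}\label{proj}
If $B$ is a smooth complex projective variety, assertion (ii) of theorem \ref{main} holds for all integral $V_4,\dots,V_{D-4}$ with $V_{D-k}\cong V_k^\vee$.
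\end{corollary}

The closest earlier result is the converse Riemann-Roch theorem of Dwyer, Weiss and Williams \cite{DWW} (see also \cite{KW}). It starts from a fibration, decides by $A$-theory whether this is equivalent to a smooth bundle, and increases the dimension of the fibres. Here only linear data are given, and in theorems \ref{main} and \ref{single} the dimension is fixed in advance. The theory of Galatius and Randal-Williams \cite{GRW} works in a fixed even dimension, but it describes the homology of the moduli spaces and does not give bundles over a prescribed base. Krannich and Kupers \cite{KK} construct topological bundles by rational embedding calculus.

The proof of theorem \ref{main} has three steps. First, a finite index subgroup of $\SL_g(\Z)$ is shown to act coherently, by self-embeddings, on a punctured connected sum of copies of $S^k\times S^l$. The use of nilpotent simplicial groups in this step follows Wilkerson \cite{Wi}. A rational Levi splitting for homotopy automorphisms of spaces is due to Berglund and Zeman \cite{BZ}. Secondly, the fibre sequence of Weiss \cite{We}, delooped by Kupers \cite{Ku}, gives an additive obstruction to replacing self-embeddings by diffeomorphisms. It is torsion when the Borel classes vanish, and theorem \ref{single} follows.

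Connected sums of such bundles do not prove theorem \ref{main}, because the individual $b(V_k)$ may be nonzero. In the third step, the $V_k$ are all placed in the same degree of a fibre of dimension $6$ or $7$, where their Borel classes can cancel. The base is now $B\times T$, and each $V_k$ is twisted by a local system on $T$ which has homology in only one degree. Taking the direct image along $T$ sends each $V_k$ to its own degree. The manifold $T$ is built by homology surgery, with ideas from \cite{CS} and \cite{Vo}.

Section \ref{s:constr} contains these constructions. Section \ref{s:appl} deduces theorems \ref{main} and \ref{single} and the corollaries, and gives the independent proof of theorem \ref{stable}.

\section{Construction of the bundles:}\label{s:constr}
\subsection{Borel classes and arithmetic groups:}
The class $b$ is additive in exact sequences, and
\begin{equation}\label{rules}
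b(V^\vee)=-b(V),\qquad b(V\otimes V')={\rm rk}(V')\,b(V)+{\rm rk}(V)\,b(V').
\end{equation}
For integral $V$, only the components $b_{4i+1}(V)$ with $i\ge1$ can be nonzero.

We use Borel's theorems \cite{Bo} (see \cite{LS} for the ranges) in the following form. Given $d$, these statements hold for all large $g$ and all finite index subgroups $\Gamma$ of the group indicated.
\begin{enumerate}
\item[(B1)] For $\SL_g(\Z)$: in degrees $\le d$, $H^*(\Gamma;\Q)$ is an exterior algebra on one generator in each degree $5,9,13,\dots$ Over $\R$, the classes $b_{4i+1}$ of the standard representation are such generators.
\item[(B2)] For $\SL_g(\Z)$: if $V$ is a nontrivial irreducible summand of a tensor product of at most $d$ copies of the standard representation and its dual, then $H^a(\Gamma;V)=H_a(\Gamma;V)=0$ for $a\le d$.
\item[(B3)] For $\Sp_{2g}(\Z)$: in degrees $\le d$, $H^*(\Gamma;\Q)$ is generated by the Chern classes of the standard bundle, with the complex structure given by ${\rm U}(g)\subset\Sp_{2g}(\R)$.
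\end{enumerate}
An arithmetic group has a classifying space with finite skeleta \cite{BS}. A torsion free one has a classifying space of dimension at most that of the ambient Lie group.

\subsection{Congruence subgroups acting on diagrams of spaces:}
A space is called \emph{finite} if it has the homotopy type of a finite complex. Postnikov truncation is denoted by $\tau_q$.

\begin{proposition}\label{action}
Let $\cD$ be an $\infty$-category with finitely many objects and finite mapping spaces. Let $Y\to X$ be a morphism of functors from $\cD$ to spaces. Assume that all their values are finite with finite fundamental groups, and that $Y\to X$ is objectwise bijective on $\pi_0$ and $\pi_1$.

Fix an object $c$, a base point in $Y(c)$ and $k\ge3$. Assume that $(X(c),Y(c))$ is $(k-1)$-connected and that $H=\pi_k(X(c),Y(c))$ is free abelian of finite rank. Let $G\subset\GL(H\otimes\Q)$ be a simply connected semisimple group over $\Q$, with a Zariski dense subgroup whose elements are induced by automorphisms of $X$ under $Y$.

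Then for every $q\ge k$ there are a principal congruence subgroup $\Gamma(m)$ of $G$ and a map $B\Gamma(m)\to B\Aut_Y(\tau_qX)$ which induces the given action on $H$.
\end{proposition}

\begin{proof}
\step{Reduction to simply connected values:}
Functors over $\tau_1X=\tau_1Y$ are the same as functors on the category of elements of $\tau_1Y$. This category has finitely many objects up to equivalence. Its mapping spaces are finite coverings of components of those of $\cD$. The values of $X$ and $Y$ on it are universal coverings of components of the old values. Automorphisms under $Y$ lie canonically over $\tau_1Y$. So we may assume that all values are simply connected.

\step{Reduction to a finite poset:}
Let $\mathcal S_q$ be the $\infty$-category of $q$-truncated spaces. Let $h\cD$ be obtained from $\cD$ by $q$-truncating the mapping spaces. Then $h\cD$ is a compact object among the $\infty$-categories $\mathcal C$ with $q$-truncated mapping spaces. Indeed, $\cD$ is presented by the Segal space
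\[N_n=\coprod{\rm Map}(c_0,c_1)\times\dots\times{\rm Map}(c_{n-1},c_n),\]
whose terms are finite. The Rezk nerve of $\mathcal C$ is $(q+4)$-coskeletal and has $(q+1)$-truncated terms. So the space of functors $\cD\to\mathcal C$ is a limit, over a finite category, of $(q+1)$-truncated spaces of maps out of $N_0,\dots,N_{q+4}$. This commutes with filtered colimits in $\mathcal C$.

The simplicial set $\cD$ is the union of its finite simplicial subsets $K$. By compactness, some $hK\to h\cD$ has a section $s$. Moreover $K$ is a localization of a finite poset $P$ \cite[\S6.3.7]{Lu}. Hence ${\rm Fun}(\cD,\mathcal S_q)$ is a retract of ${\rm Fun}(K,\mathcal S_q)$, which is a full subcategory of ${\rm Fun}(P,\mathcal S_q)$. An action on the restriction of $\tau_qX$ to $P$ therefore gives an action on $\tau_qX$. We may thus take $\cD=P$, replacing $c$ by an element above $s(c)$.

\step{A free model:}
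Represent $Y$ by a diagram of finite simplicial sets. A map between finite simply connected complexes is equivalent to the attachment of finitely many cells of dimension $\ge2$. By induction over $P$, the diagram $X$ is obtained from $Y$ by attaching finitely many such cells, a cell attached at $p$ being present at every $p'\ge p$.

Use the Quillen equivalence of Dwyer and Kan \cite{DK} between simplicial sets and simplicial groupoids with a constant set of objects. Let $\cG_Y$ be the loop groupoid of $Y$. Then $X$ is modelled by a diagram $\cG$ obtained from $\cG_Y$ by freely adjoining one loop $x$ of degree $n$ for each $(n+1)$-cell. Here $d_ix=1$ for $i>0$, and $d_0x$ represents the attaching map. As $\cG$ is fibrant, and cofibrant under $\cG_Y$, every automorphism of $X$ under $Y$ is represented by an endomorphism $f$ of $\cG$ which fixes $\cG_Y$.

Abelianize the vertex groups of $\cG$, divide by the image of those of $\cG_Y$, and pass to normalized chains. The result $C$ is a bounded complex of free $P$-modules with the loops $x$ as basis. It is the cellular complex of $(X,Y)$, shifted by one. By the Hurewicz theorem, abelianization identifies $H$ with $H_{k-1}(C(c))$.

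\step{One can choose $f$ invertible on $C\otimes\Q$:}
The incidence algebra of $P$ over $\Q$ is finite dimensional. So $C\otimes\Q$ is the sum of a minimal complex and a contractible one. The homotopy equivalence $f_*$ induces an automorphism of the first summand. It is chain homotopic to the sum of this automorphism and the identity of the second. Thus $f_*+dh+hd$ is invertible for some rational $h$ of degree one. Invertibility is a Zariski open condition on $h$, so we can take $h$ integral.

Every such $h$ is induced by a homotopy of $f$ relative to $\cG_Y$. To see this, build the homotopy one generator at a time. For $x$ of degree $n$, one must extend a map from $\Delta^n\times0\cup\partial\Delta^n\times\Delta^1$ to $\Delta^n\times\Delta^1$, with values in a vertex group. An extension exists by the Kan condition. On the top simplex adjacent to $\Delta^n\times1$, it can be multiplied by any Moore chain of degree $n+1$. Moore chains surject onto $C_{n+1}$, so the induced chain homotopy can be given the value $h(x)$. The other end of this homotopy is the desired $f$. It is rationally invertible on the abelianization of every vertex group, in every degree.

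\step{An algebraic group:}
Let $\mathcal N$ be the quotient of $\cG$ by the $r$-th terms of the lower central series of the vertex groups. These vertex groups are connected free simplicial groups. By Curtis' theorem \cite{Cu}, the connectivity of their $r$-th terms tends to infinity with $r$. Fix $r\ge2$ such that $\cG\to\mathcal N$ is bijective on $\pi_i$ for $i\le q$. By passing to the coskeleton, an action on the simplicial degrees $n\le q+1$ of $\mathcal N$ which fixes $\cG_Y$ gives an action on $\tau_qX$ under $Y$.

For $p\in P$, $n\le q+1$ and a vertex $a$ of $Y(p)$, the vertex group $N_{p,n,a}$ of $\mathcal N$ is finitely generated and free nilpotent. Let $\mathfrak n_{p,n,a}$ be its rational Malcev Lie algebra. Let $A\subset\prod\GL(\mathfrak n_{p,n,a})$ consist of the families of Lie algebra automorphisms which
\begin{itemize}
\item commute with the simplicial operators, with the arrows of $P$, and with conjugation by the morphisms of $\cG_Y$;
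\item fix the logarithms of the loops of $\cG_Y$.
\end{itemize}
This is a linear algebraic group over $\Q$. Every morphism of $\mathcal N$ is the product of a loop and a morphism coming from $\cG_Y$. Hence an element of $A(\Q)$ which preserves all the groups $N_{p,n,a}$ defines an automorphism of the truncation of $\mathcal N$ fixing $\cG_Y$.

The action on $H_{k-1}(C(c)\otimes\Q)$ is an algebraic representation $\rho\colon A\to\GL(H\otimes\Q)$. An endomorphism of a nilpotent Lie algebra which is invertible on the abelianization is invertible. So each $f$ of the previous step gives a point of $A(\Q)$. The closed subgroup $\rho(A)$ therefore contains $G$. By Levi's theorem, the surjection $\rho^{-1}(G)\to G$ has a section on Lie algebras. Since $G$ is semisimple and simply connected, it integrates to a homomorphism $\sigma\colon G\to A$ over $\Q$, with $\rho\sigma={\rm Id}$.

\step{Integrality:}
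In Malcev coordinates, $N_{p,n,a}$ is the set of integral points of $\mathfrak n_{p,n,a}$. For a generator $z$ of this group, the coordinates of $\sigma(\gamma)z$ are polynomials in $\gamma\in G$. They have rational coefficients and are integral at $\gamma=1$. So they are integral on $\Gamma(m)$ if $m$ is divisible enough. Only finitely many $z$ are involved. Thus some $\Gamma(m)$ preserves all the $N_{p,n,a}$, which gives the required action.
\end{proof}

\subsection{Families of self-embeddings:}
Suppose that $3\le k<l$ or that $k=l=3$, and put $w=k+l$. Let $M_g$ be the boundary connected sum of $g$ copies of $S^k\times S^l$ minus an open disc. Split its boundary into two discs. Let $\Emb(M_g)$ be the monoid of self-embeddings which fix the first disc pointwise. Let $\Emb^\times(M_g)$ be the union of its invertible components. Let $\Emb^{\cong}(M_g)$ be the union of the components which contain a diffeomorphism fixing the whole boundary.

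Take $g\ge2$. Put $G=\SL_g$ if $k<l$, and $G=\Sp_{2g}$ if $k=l=3$. Every element of $G(\Z)$ is induced on $H_k(M_g;\Z)$ by a diffeomorphism fixing the boundary. For $k=l=3$ see \cite{Kr}. For $k<l$, the closed connected sum bounds a disc with $g$ trivial $k$-handles, and handle slides realize the elementary matrices.

\begin{proposition}\label{emb}
There are a subgroup $\Gamma\subset G(\Z)$ of finite index and a map $B\Gamma\to B\Emb^{\cong}(M_g)$ which induces the standard action of $\Gamma$ on $H_k(M_g;\Z)$.
\end{proposition}

\begin{proof}
Remove the second boundary disc from $M_g$. This gives a manifold $\check M$ with boundary $\R^{w-1}$, whose monoid of self-embeddings fixing the boundary is equivalent to $\Emb(M_g)$. Let $U_j$ be the disjoint union of the collar $\R^{w-1}\times[0,1)$ and $j$ copies of $\R^w$. Let $\cD$ be the opposite of the category of $U_0,\dots,U_r$ and embeddings fixing the boundary. Put
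\[X(U)=\Emb_\partial(U,\check M),\qquad Y(U)=\Emb_\partial(U,U_0).\]
Since ${\rm Map}(Y,X)\simeq X(U_0)$ is contractible, $\Aut_Y(X)\simeq\Aut(X)$, and likewise for $\tau_qX$.

All these spaces, and the mapping spaces of $\cD$, are equivalent to configuration spaces of points with frames. As $M_g$ is $2$-connected, the hypotheses of proposition \ref{action} hold. We take $c=U_1$, for which $H=\pi_k(M_g)=H_k(M_g;\Z)$.

The manifold $\check M$ is built from its collar by handles of index at most $l\le w-3$. By the convergence theorem of embedding calculus \cite{GK,GW}, in the form of \cite[\S9]{BW}, the connectivity of the map of monoids $\Emb(M_g)\to{\rm End}(X)$ tends to infinity with $r$.

For fixed $r$, the functor $X$ is a finite colimit of representable ones. Indeed, for disjoint closed subsets $A_0,\dots,A_r$ of the interior, every configuration of at most $r$ points misses some $A_i$. So $X$ is the colimit of the functors attached to the complements of the nonempty unions of the $A_i$. Take for the $A_i$ parallel cocores of a handle of highest index, or whole discs if only $0$-handles remain, and argue by induction. It follows that the connectivity of $\Aut(X)\to\Aut(\tau_qX)$ tends to infinity with $q$.

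Choose $r$, then $q$, so that $B\Emb^\times(M_g)\to B\Aut(\tau_qX)$ is more than $(\dim G)$-connected. We may take the group $\Gamma(m)$ of proposition \ref{action} torsion free. Its action then lifts to a map $B\Gamma(m)\to B\Emb^\times(M_g)$.

Finally, $\pi_0\Emb^{\cong}$ has finite index in $\pi_0\Emb^\times$. The complement of an invertible self-embedding is a contractible manifold with parametrized boundary $S^{w-1}$. As $w\ge6$, there are finitely many of these up to diffeomorphism relative to the boundary: they correspond to homotopy $w$-spheres. Two embeddings with the same complement differ by a diffeomorphism of $M_g$ fixing the boundary. It remains to pass to a subgroup of finite index of $\Gamma(m)$.
\end{proof}

\subsection{Smoothing of these families:}
\begin{proposition}\label{smooth}
Given $d$, for all large $g$ there is a subgroup $\Gamma\subset\SL_g(\Z)$ of finite index with the following property. Let $K$ be a compact manifold of dimension at most $d$, and $L$ a lattice of rank $g$ on $K$ with monodromy in $\Gamma$. If $k<l$, assume that $b(L)=0$. Then for all multiples $N$ of some positive integer there is a smooth $M_{Ng}$-bundle over $K$, with trivialized boundary, such that
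\[H_k\cong L^{\oplus N}\ \text{ and }\ H_l\cong(L^\vee)^{\oplus N}\quad\text{if }k<l,\qquad
H_3\cong(L\oplus L^\vee)^{\oplus N}\quad\text{if }k=l=3.\]
Moreover, its fibrewise reduced rational chain complex is the direct sum of its homology bundles.
\end{proposition}

\begin{proof}
Put $\cM_g=B{\rm Diff}_\partial(M_g)$. Boundary connected sum makes $\coprod_g\cM_g$ an algebra over the operad of little $w$-cubes, and $\cM_0=B{\rm Diff}_\partial(D^w)$ is a connected subalgebra. Let $\cM_0$ act by gluing in the first direction. Kupers \cite[\S4]{Ku} identifies $\cM_g\to\cM_g\hq\cM_0$ with the natural map $\cM_g\to B\Emb^{\cong}(M_g)$. So there is a fibre sequence
\[\cM_g\longrightarrow B\Emb^{\cong}(M_g)\simeq\cM_g\hq\cM_0\overset{\omega}\longrightarrow B\cM_0.\]
Gluing in the second direction gives sum maps
\[(\cM_g\hq\cM_0)\times(\cM_{g'}\hq\cM_0)\longrightarrow\cM_{g+g'}\hq\cM_0.\]
It also makes $B\cM_0$ a simply connected loop space, and $\omega$ takes sums to products. The pointed homotopy type of the fibre is defined over the quotients, since discs are contractible, and it takes sums to wedges.

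Let $\Gamma'\subset G(\Z)$ be given by proposition \ref{emb}. If $k<l$, take $\Gamma=\Gamma'$. If $k=l=3$, take the preimage of $\Gamma'$ under the homomorphism $\SL_g\to\Sp_{2g}$ given by $L\mapsto L\oplus L^\vee$. In both cases $L$ defines
\[f\colon K\longrightarrow B\Gamma'\longrightarrow\cM_g\hq\cM_0.\]
The first arrow is zero on rational cohomology of positive degree. For $k<l$ this follows from (B1) and $b(L)=0$. For $k=l=3$ it follows from (B3), because the complex bundle which occurs is the flat bundle $L\otimes\mathbb C$.

The rationalization of the loop space $B\cM_0$ is a product of Eilenberg-MacLane spaces. So $\omega f$ is rationally null. Since $K$ is finite, $\omega f$ has finite order in the nilpotent group $[K,B\cM_0]$ \cite{HMR}. If $N$ is a multiple of this order, the $N$-fold sum of $f$ lifts to $\cM_{Ng}$. This gives a smooth bundle with the stated homology.

The last assertion is only at issue for $k<l$. The obstruction to splitting the chain complex of $f$ comes from $H^{l-k+1}(\Gamma;V^\vee\otimes V^\vee)$, where $V$ is the standard representation. This group vanishes for large $g$ by (B2). The chain complex of our bundle is the sum of $N$ copies of that of $f$.
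\end{proof}

\subsection{Manifolds with twisted homology in a single degree:}
\begin{proposition}\label{T}
Let $t=2u\ge6$, let $\varepsilon\in\{0,1\}$, and let $J$ be the set of $j\equiv\varepsilon\bmod2$ with $1\le j\le u$. Let $n$ be large in terms of $t$, and let $\Gamma_0\subset\SL_n(\Z)$ be any subgroup of finite index. There is a closed connected oriented $t$-manifold $T$ with lattices $E_j$ $(j\in J)$, of rank $n$ and with monodromy in $\Gamma_0$, such that:
\begin{enumerate}
\item[(a)] $H_a(T;E_j\otimes\Q)$ has dimension $2n$ if $a=j$, and is zero otherwise;
\item[(b)] $b(E_j)=0$;
\item[(c)] $T\times D^w$ embeds in $S^{t+w}$ for every $w\ge3$.
\end{enumerate}
\end{proposition}

By Poincar\'e duality, $E_j^\vee$ then has rational homology of dimension $2n$, concentrated in degree $t-j$.

\begin{proof}
Let $E_j$ be the standard representation of the $j$-th factor of $G=(\SL_n)^J$. Let $\mathcal E$ be the set of all $E_j$ and $E_j^\vee$. In this proof, coefficients of homology are tensored with $\Q$.

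\step{A target space:}
Let $Y_0$ be the homotopy fibre of a map $B\Gamma_0\to\prod K(\Z,4i+1)$ which represents integral multiples of the generators in (B1), up to degree $t+2$. Put $Y=Y_0^J$. Let $V$ be a summand of a tensor product of at most $t+2$ members of $\mathcal E$. By (B1), (B2), the Serre spectral sequence and the K\"unneth formula,
\begin{equation}\label{Y}
H_a(Y;V)=0\quad\text{for }0<a\le t.
\end{equation}
Let $X\to Y$ be the fibration associated with the action of $\Gamma_0^J$ on
\[F=\prod_{j\in J,\ j<u}K\big((E_j^\vee)^{\oplus2n},j\big),\]
where the $E_j^\vee$ are taken over $\Z$. The space $X$ has finite skeleta. If $V$ is a product of one or two members of $\mathcal E$ and $a\le u$, then \eqref{Y} gives $H_a(X;V)=(H_a(F;\Q)\otimes V)_G$.

Now $H_*(F;\Q)$ is the free graded commutative algebra on the $(E_j^\vee)^{\oplus2n}$, placed in degree $j$. Take $n>u+2$. The action of the centre of $G$ shows that a tensor product occurring here can have invariants only if it contains each $E_j$ as often as $E_j^\vee$. Hence, for $a\le u$ and $E,E'\in\mathcal E$,
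\begin{equation}\label{X}
H_a(X;E_j)=\begin{cases}\Q^{2n}&\text{if }a=j<u,\\0&\text{otherwise,}\end{cases}
\qquad H_a(X;E_j^\vee)=0,\qquad H_1(X;E\otimes E')=0.
\end{equation}

Put $\Pi=\pi_1X$ and $R=\prod_{E\in\mathcal E}{\rm End}(E\otimes\Q)$. The members of $\mathcal E$ are absolutely irreducible and pairwise distinct, so $\Q\Pi\to R$ is onto. Its kernel $I$ is stable under the involution $\gamma\mapsto\bar\gamma=\gamma^{-1}$. The space $I/I^2={\rm Tor}_1^{\Q\Pi}(R,R)$ is a sum of groups $H_1(\Pi;E\otimes E')$, so $I=I^2$ by \eqref{X}.

Since $I$ has finite codimension in a finitely generated algebra, it is finitely generated as a left ideal. Let $v$ be a column of generators lying in $\Z\Pi$. From $I=I^2$ we get $v=Av$ for a square matrix $A$ with entries in $I$. Clearing the denominators of $1-A$ gives a matrix $Q$ over $\Z\Pi$ such that
\begin{equation}\label{nak}
Qv=0,\qquad Q\equiv m\cdot{\rm Id}\ \bmod I\quad\text{for an integer }m\ne0.
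\end{equation}

\step{A first approximation:}
Let $N_1\subset\R^{t+1}$ be a regular neighbourhood of a finite complex equivalent to the $u$-skeleton of $X$. Its boundary $T_1$ is stably framed, has even Euler characteristic, and has a $u$-connected map to $X$. Its homology with coefficients in $E\in\mathcal E$ is given by \eqref{X} in degrees $<u$, and by Poincar\'e duality in degrees $>u$. Put
\[\rho=(-1)^u\big(\tfrac12\chi(T_1)-(-1)^\varepsilon\big).\]
The Euler characteristic shows that $H_u(T_1;E_j)$ has dimension $2n\rho$ if $j<u$, and $2n\rho+2n$ if $j=u$. As $J$ contains some $j<u$, we have $\rho\ge0$.

For each $j$, choose a subspace of dimension $n\rho$ in $H_u(T_1;E_j)$. Then choose a subspace of dimension $n\rho$ of its annihilator in the dual space $H_u(T_1;E_j^\vee)$. Together these subspaces define a free $R$-submodule of rank $\rho$ of $H_u(T_1;R)$, on which the intersection form vanishes.

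By \eqref{X}, $H_u(X;R)=0$. The Hurewicz theorem then shows that $\pi_{u+1}(X,T_1)\otimes\Q$ surjects onto $H_u(T_1;R)$. So this submodule has a basis which lifts to elements $x_1,\dots,x_\rho$ of $\pi_{u+1}(X,T_1)$.

\step{Surgery in the middle dimension:}
We use \cite[theorems 1.1 and 5.2]{Wall}. Elements of $\pi_{u+1}(X,T_1)$ determine framed immersed $u$-spheres. These have intersections $\lambda$ in $\Z\Pi$, and self-intersections $\mu$ in $\Z\Pi$ modulo the elements $a-(-1)^u\bar a$, with $\lambda(x,x)=\mu(x)+(-1)^u\overline{\mu(x)}$. As $u\ge3$, framed surgery is possible on any finite family on which $\lambda$ and $\mu$ vanish.

We know that $\lambda(x_i,x_{i'})\in I$. Also $\mu(2x_i)$ is the class of $2\lambda(x_i,x_i)$. So after doubling the $x_i$, there is a matrix $\psi$ with entries in $I\cap\Z\Pi$ such that
\[\lambda(x_i,x_{i'})=\psi_{ii'}+(-1)^u\overline{\psi_{i'i}},\qquad\mu(x_i)=[\psi_{ii}].\]
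Let $\hat v$ and $\hat Q$ be the block diagonal matrices made of $\rho$ copies of $v$ and of $Q$. After multiplying the $x_i$ by a further integer, we can write $\psi=c\,\hat v$ for a matrix $c$ over $\Z\Pi$.

Take the connected sum of $T_1$ with one standard $S^u\times S^u$ for each row $\alpha$ of $\hat v$, mapped trivially to $X$. This adds hyperbolic pairs $e_\alpha,f_\alpha$. On the $x_i,e_\alpha,f_\alpha$, the pair $(\lambda,\mu)$ comes from the sesquilinear form $\psi$ extended by $\psi(e_\alpha,f_\alpha)=1$, all other new values being zero. Our convention is $\psi(xa,yb)=\bar a\,\psi(x,y)\,b$. Put
\[x_i'=x_i-\sum_\alpha e_\alpha\overline{c_{i\alpha}}+\sum_\alpha f_\alpha\hat v_{\alpha i},\qquad
e_\beta'=\sum_\alpha e_\alpha\overline{\hat Q_{\beta\alpha}}.\]
The matrix $\psi(x',x')$ is $\psi-c\hat v=0$. The matrix $\psi(e',x')$ is $\hat Q\hat v=0$ by \eqref{nak}. The matrices $\psi(x',e')$ and $\psi(e',e')$ are zero as well. So we can perform surgery on all the $x_i'$ and $e_\beta'$. Let $T\to X$ be the result.

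\step{Verification:}
Modulo $I$ we have $\hat v\equiv0$ and $e_\beta'\equiv me_\beta$. So the $x_i'$ and $e_\beta'$ are linearly independent over $R$. By Poincar\'e duality, for each $E\in\mathcal E$, intersection with these spheres maps the middle homology with coefficients in $E$ onto a sum of copies of $E$, one for each sphere. Hence the surgeries do not change the homology with coefficients in $E$ in degrees $<u$. By duality they do not change it in degrees $>u$. Finally
\[\chi(T)=\chi(T_1)-(-1)^u2\rho=2(-1)^\varepsilon,\]
which determines the homology in degree $u$ and proves (a).

The $E_j$ come from $Y$, so (b) follows from \eqref{Y} with $V=\Q$.

By construction $T$ bounds a parallelizable manifold $N$ with handles of index at most $u+1$. The parallelizable manifold $N\times D^{w-1}$ immerses in $\R^{t+w}$. Its spine has dimension less than $(t+w)/2$, so it embeds by general position. It contains $T\times D^w$, which proves (c).
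\end{proof}

\section{Applications:}\label{s:appl}
\subsection{The converse in a fixed dimension:}
A finite covering is injective on real cohomology. So the necessity of the conditions in theorems \ref{main} and \ref{single} follows from \eqref{BL}. In theorem \ref{single}, the left hand side of \eqref{BL} is $\pm2Np^*b(L)$.

\begin{proof}[Proof of theorem \ref{single}]
Suppose that $b(L)=0$ and $L\ne0$. Replace $L$ by a multiple of large rank $g$. Pass to a finite covering on which the monodromy lies in the group $\Gamma$ of proposition \ref{smooth}. Apply that proposition, and close each fibre with a disc.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Assume (i). We construct a bundle with $H_k(Z;\Q)\cong p^*(V_k^\vee)^{\oplus N}$.

\step{Spinning:}
The following construction is a version of frame spinning \cite{Ro}. Let $T\times D^w\subset S^D$, where $T$ is closed of dimension $t=D-w$. Suppose given a bundle over $B'\times T$ as in proposition \ref{smooth}, with fibre $M'$. For $y\in B'$, let $P_y$ be its total space over $\{y\}\times T$, and put
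\[Z_y=\big(S^D\setminus(T\times{\rm int}\,D^w)\big)\cup_{T\times S^{w-1}}P_y.\]
These manifolds form a smooth bundle over $B'$, with closed connected oriented fibres. A fibrewise map $M'\to D^w$ fixing the boundary gives a map $Z_y\to S^D$ of degree one. By excision,
\[H_a(Z_y)\cong H_{a+1}(S^D,Z_y)\cong H_{a+1}(T\times D^w,P_y)\qquad(0<a<D).\]
The last group is the homology of $T$ with coefficients in the reduced chain complex of $M'$. This complex splits rationally, so we obtain isomorphisms of flat bundles on $B'$:
\begin{equation}\label{spin}
H_a(Z;\Q)\cong\bigoplus_{i>0}H_{a-i}\big(T;H_i(M';\Q)\big)\qquad(0<a<D).
\end{equation}

\step{Odd $D$:}
Take $(k,l)=(3,4)$, $t=D-7\ge6$ and $\varepsilon=1$. For odd $j$ with $1\le j\le t-1$, choose a lattice $L_j$ in $V_{3+j}^\vee$. The degrees $3+j$ are all the even degrees between $4$ and $D-4$. By duality and \eqref{rules}, condition (i) reads
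\begin{equation}\label{even}
\sum_jb(L_j)=0.
\end{equation}
If all $L_j$ vanish, take $Z=S^D$. Otherwise put $d=\dim B+t$. Choose $n$ so large that proposition \ref{T} applies, and that proposition \ref{smooth} applies in every rank $g\ge n$. Put $E_j=E_{t-j}^\vee$ for $j>t/2$, and consider the representation
\[\cL=\bigoplus_jL_j\boxtimes E_j\]
of $\pi_1B\times\SL_n(\Z)^J$. Its rank $g$ is at least $n$. Let $\Gamma\subset\SL_g(\Z)$ be given by proposition \ref{smooth}. The preimage of $\Gamma$ has finite index. It therefore contains $\pi_1B'\times\Gamma_0^J$, for a finite covering $B'$ and a subgroup $\Gamma_0$ of finite index. Now let $T$ be given by proposition \ref{T} for this $\Gamma_0$.

Then $\cL$ is a lattice on $B'\times T$ with monodromy in $\Gamma$. By \eqref{rules}, \eqref{even} and proposition \ref{T}(b),
\[b(\cL)=n\sum_jb(L_j)+\sum_j{\rm rk}(L_j)\,b(E_j)=0.\]
So proposition \ref{smooth} gives a bundle over $B'\times T$ with $H_3=\cL^{\oplus N}$ and $H_4=(\cL^\vee)^{\oplus N}$. Spin it, using proposition \ref{T}(c). By \eqref{spin} and proposition \ref{T}(a), the rational homology of $Z$ is $(V_{3+j}^\vee)^{\oplus2nN}$ in degree $3+j$. It is $V_{3+j}^{\oplus2nN}$ in degree $4+t-j=D-(3+j)$, and zero in the other degrees between $0$ and $D$. This proves (ii).

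\step{Even $D$:}
Take $(k,l)=(3,3)$ and $t=2u=D-6\ge6$. For $1\le j<u$, choose a lattice $L_j$ in $(V_{3+j}^\vee)^{\oplus2}$. Choose a lattice $L_u$ in the self-dual bundle $V_{D/2}$. For each parity $\varepsilon$, put
\[\cL_\varepsilon=\bigoplus_{j\le u,\ j\equiv\varepsilon}L_j\boxtimes E_j,\]
and ignore it if it is zero. Choose $n$, then $B'$ and $\Gamma_0$, then a manifold $T_\varepsilon$ as before, with the same $n$ and $B'$ for both parities. No condition on $b(\cL_\varepsilon)$ is needed. Proposition \ref{smooth} gives bundles over $B'\times T_\varepsilon$ with $H_3=(\cL_\varepsilon\oplus\cL_\varepsilon^\vee)^{\oplus N}$, for a common $N$.

Embed the two manifolds $T_\varepsilon\times D^6$ in disjoint balls of $S^D$ and spin along their union. By \eqref{spin}, the rational homology in degree $3+j$ is $(L_j\otimes\Q)^{\oplus2nN}$ for $j<u$. In degree $D/2$ it is $((L_u\oplus L_u^\vee)\otimes\Q)^{\oplus2nN}$. The higher degrees follow by duality. So $H_a(Z;\Q)\cong(V_a^\vee)^{\oplus4nN}$ for $0<a<D$.
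\end{proof}

\subsection{Relations between Borel classes:}\label{s:rel}
\begin{proof}[Proof of corollary \ref{rel}]
Fix a nonzero element of the exterior algebra. Take for $B$ a compact manifold with a highly connected map to a product of copies of $B\SL_g(\Z)$, one for each $k$ with $4\le k\le(D-2)/2$. Let $V_k$ be the standard bundles. By (B1), for large $g$ the element is nonzero on their Borel classes.

If $D$ is even, put $V_{D/2}=0$. If $D$ is odd, define $V_{(D-1)/2}$ as a sum of the $V_k$ or their duals, in such a way that $\sum_{k<D/2}(-1)^kb(V_k)=0$. Complete by duality and apply theorem \ref{main}. Multiplying all the generators by $N$ rescales each monomial, and $p^*$ is injective. So the element is nonzero on the resulting bundle.
\end{proof}

\begin{proof}[Proof of corollary \ref{proj}]
By Reznikov's theorem \cite{Re}, the Borel classes of degree at least $3$ of a flat bundle on a smooth projective variety vanish. So all $b(V_k)$ are zero.
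\end{proof}

\subsection{The converse without covering:}
The main point of theorem \ref{stable} is to realize a flat bundle by a family of finite spectra. This is a rational version of Steenrod's problem on Moore spaces.

Put $d=\dim B$, and let $e$ be the product of the orders of the stable stems $\pi_1^s,\dots,\pi_d^s$. Say that a local system $W$ of abelian groups on a space \emph{lifts} if $W=\pi_0F$ for a family of spectra $F$ such that $\pi_iF=0$ for $i\notin[0,d]$, and $\pi_i^s\otimes W\to\pi_iF$ is bijective for $1\le i\le d$. This property is preserved by sums, pullbacks and direct images along finite coverings.

A lattice on $B$ which lifts is the homology of a family of finite sums of sphere spectra $\mathbb S$. Indeed $B\Aut(\mathbb S^{\oplus n})\to B\Aut(\tau_d\mathbb S^{\oplus n})$ is $(d+1)$-connected.

\begin{lemma}\label{lift}
(a) If $W$ lifts and $W'\to W$ is bijective modulo $e$, then $W'$ lifts.

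(b) If $W$ is torsion free and lifts, then $W/e$ lifts.

(c) Let $p$ be a prime and $p^a$ the largest power of $p$ dividing $e$. Let $W$ be a finite free $\Z/p^a$-module with an automorphism of order $k$. Then $W$ lifts over $B(\Z/kr)$ for some power $r$ of $p$. If $k$ is prime to $p$, it lifts over $B(\Z/k)$.
\end{lemma}

\begin{proof}
Write $HW$ for the family of Eilenberg-MacLane spectra. For (a), take $F\times_{HW}HW'$.

For (b), $F$ is the fibre of a map $HW\to\Sigma\tau_{\ge1}F$. The Postnikov filtration shows that $e$ annihilates the identity of the target. So this map factors through $H(W/e)$, and the fibre of the new map lifts $W/e$.

For (c), lift the automorphism to a matrix invertible over $\Z_{(p)}$ and let it act on a sum of $p$-local spheres. By (b) over the circle, we get a lift $F$ of $W$ with an automorphism $\varphi$ inducing the given one. The homotopy groups of ${\rm End}(F)$ are finite $p$-groups, and almost all vanish. The endomorphism $\varphi^k-1$ is zero on all homotopy groups of $F$, hence nilpotent. So $\varphi^k$ has $p$-power order in $\pi_0\Aut(F)$, and we get a homomorphism $\Z/kr\to\pi_0\Aut(F)$ for some power $r$ of $p$. The finitely many successive obstructions to lifting it to $B\Aut(F)$ lie in cohomology groups of degree at least $3$, with finite $p$-primary coefficients. Each is killed by inflation, after multiplying $r$ by a power of $p$. If $k$ is prime to $p$, restrict along a section of $\Z/kr\to\Z/k$.
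\end{proof}

Call a flat rational bundle \emph{realizable} if there is a family of finite spectra whose rational homology is this bundle, concentrated in degree $0$.

\begin{proposition}\label{real}
Every integral flat bundle $V=L\otimes\Q$ on $B$ has a realizable positive multiple.
\end{proposition}

\begin{proof}
Realizability is preserved by sums and by direct images along finite coverings. In particular permutation bundles are realizable. Moreover, if $V'$ and $V\oplus V'$ are realizable, so is $V$. Indeed $B$ is a finite complex, so a multiple of the inclusion of $V'$ is induced by a map of families, and one takes its cofibre.

Let $\hat\pi$ be the profinite completion of $\pi_1B$, and write $B_H$ for the covering given by an open subgroup $H$. Fix $\gamma\in\hat\pi$ and a prime power $p^a$ as in lemma \ref{lift}(c). We claim that there are an open subgroup $H\ni\gamma$, a finite $H$-set $S$ and an $H$-stable $\Z_p$-lattice $\Lambda\subset(L\oplus\Z[S])\otimes\Q_p$ such that $\Lambda/p^a$ lifts over $B_H$. Let $K$ be the closed subgroup generated by $\gamma$, and $C$ its image in $\GL(L\otimes\Z_p)$.

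Suppose that $C$ is infinite. Let $k$ be the order of $\gamma$ on $L/p^a$, and take $r$ from lemma \ref{lift}(c). The $p$-Sylow subgroup of $C$ is infinite. So there is an open normal subgroup $U$, acting trivially on $L/p^a$, modulo which the order of $\gamma$ is a multiple of $kr$. For $H=KU$, the local system $L/p^a$ on $B_H$ comes from $B(\Z/kr)$. Take $S=\emptyset$ and $\Lambda=L\otimes\Z_p$.

Suppose that $C$ is finite. Write $C=C_p\times C'$, where $C_p$ is a cyclic $p$-group and $C'$ is cyclic of order prime to $p$. Let $C_i\subset C_p$ be the subgroup of index $p^i$. The irreducible $\Q_pC$-modules are the $\Q(\zeta_{p^i})\otimes_\Q E$, where $E$ is an irreducible $\Q_pC'$-module. This is because $E$ is an unramified extension of $\Q_p$. So $L\otimes\Q_p$ is an integral combination of the modules $\Q[C_p/C_i]\otimes E$. Add enough copies of $\bigoplus_i\Q[C_p/C_i]\otimes\Q[C']=\bigoplus_i\Q[C/C_i]$ to make the coefficients nonnegative. This defines $S$.

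We obtain a $C$-stable lattice $\Lambda$ which is a sum of modules $\Z[C_p/C_i]\otimes O$, with $O$ a $\Z_pC'$-lattice. Each $O/p^a$ lifts over $BC'$ by lemma \ref{lift}(c). By pullback and direct image, $\Lambda/p^a$ lifts over $BC$. For a small open normal subgroup $U$, the map $K\to C$ extends to $H=KU$, trivially on $U$, and makes $S$ an $H$-set. If $U$ is small enough, it preserves $\Lambda$ and acts trivially on $\Lambda/p^a$. Then $\Lambda/p^a$ on $B_H$ comes from $BC$. The claim is proved.

Intersect the groups $H$, and take the disjoint union of the sets $S$, over the primes dividing $e$. At each such prime, complete $\Lambda$ by the standard lattice of the other sets $S$. These local lattices define an $H$-stable lattice in $V\oplus\Q[S]$ whose reduction modulo $e$ lifts. By lemma \ref{lift}(a) this lattice lifts. Cancelling $\Q[S]$, we see that every $\gamma$ lies in an open subgroup $H$ such that $V$ is realizable over $B_H$.

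Finitely many such $H$ cover $\hat\pi$. Let $U$ be an open normal subgroup contained in all of them. Each cyclic subgroup of $\hat\pi/U$ lies in some $H/U$. By Artin's induction theorem, $\Q^{\oplus N}\oplus\Q[S_1]\cong\Q[S_2]$ for some $N\ge1$ and finite $\hat\pi/U$-sets $S_1,S_2$ with cyclic stabilizers. Both bundles $V\otimes\Q[S_i]$ are realizable, by direct image. Hence so is $V^{\oplus N}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{stable}]
The condition is necessary: apply \eqref{BL} to the fibrewise boundary and to the fibrewise double, and use the Mayer-Vietoris sequence.

Conversely, proposition \ref{real} gives a family $X$ of finite spectra with rational homology $(V_i^\vee)^{\oplus N}$ in degree $i$. It has a class $[X]\in A(*)^0(B)$ in Waldhausen's $K$-theory, which is additive under sums. The map $A(*)\to K(\Z)$ is a rational equivalence \cite{Wa}. So for the cofibre ${\rm Wh}(*)$ of $\mathbb S\to A(*)$, the group ${\rm Wh}(*)^0(B)\otimes\Q$ is $\bigoplus_{i\ge1}H^{4i+1}(B;\Q)$, and it is detected by the Borel classes. By additivity, those of $[X]$ are given by $-N\sum_i(-1)^ib(V_i)=0$. After replacing $X$ by a multiple, the image of $[X]$ in ${\rm Wh}(*)^0(B)$ is therefore zero.

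For large $s$, Freudenthal's theorem shows that $\Sigma^sX$ is the fibrewise suspension spectrum of a fibration with a section, whose fibres $Z$ are finite and highly connected. The converse Riemann-Roch theorem \cite[part III]{DWW} states that such a fibration is equivalent to a smooth bundle of compact manifolds if and only if its $A$-theory Euler characteristic lifts fibrewise along $\Sigma^\infty Z_+\to A(Z)$. For large $s$, the map ${\rm Wh}(Z)\to{\rm Wh}(*)$ is more than $(d+1)$-connected \cite{Wa}. So the obstruction to this lift is the image of $1+(-1)^s[X]$ in ${\rm Wh}(*)^0(B)$, which is zero.
\end{proof}

\subsection{Some comments about the hypotheses:}
Some lower bound on the dimension is needed for a converse of this kind. Let $\pi_1B=\SL_3(\Z)$, with standard lattice $L$. Homomorphisms from finite index subgroups of $\SL_3(\Z)$ to mapping class groups of surfaces have finite image \cite{FM}. So no positive multiple of $L\oplus L^\vee$ is the first homology of a surface bundle over a finite covering of $B$. By proposition \ref{smooth}, such a multiple is the middle homology of a bundle of $6$-manifolds.

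Three questions are left open. We do not know the best bound on $D$ in theorem \ref{main}, nor whether the degrees $1$, $2$ and $3$ can also be prescribed. We do not know whether the covering can be removed while $D$ stays fixed. Finally, the proofs do not identify the least multiple $N$. The integral refinement of \eqref{BL} in \cite{DWW} gives torsion conditions which this integer must satisfy.

\end{document}
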